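\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lmm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\ext}[1]{[\![#1]\!]}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\sL}{\mathsf L}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\allowdisplaybreaks

\begin{document}

\title{Exponential conservation laws and spin diffusion\\ in the easy-axis XXZ chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the spin-$1/2$ XXZ chain on $\Z$ with anisotropy $|\Delta|>1$ at
infinite temperature. We prove that the second moment of the spin correlation
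function is asymptotically linear in time, with a finite and strictly positive
slope. Thus the spin Drude weight vanishes and the Green--Kubo diffusion constant
exists. The proof uses exponentials of the integrated magnetization, which
appear as duality functions in the asymmetric exclusion process. Recorded in a
$(K+1)$-dimensional representation of $U_q[\mathfrak{sl}(2)]$, the two exponentials
$q^{\pm\mathrm{height}}$ give two conserved densities whose product is
exponentially small in $K$. This forces the spin current to be quadratic in the
fluctuations of conserved fields, and yields a limit formula for the diffusion constant.
\\[.3cm]\textbf{Keywords:} XXZ chain, Diffusion, Green--Kubo formula, Quantum algebras
\\[.3cm]\textbf{AMS subject classifications:} 82C10. Secondary: 82C23, 82C70
\end{abstract}

\section{Introduction}

\subsection{Informal overview: Model, main tools, and results}

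The XXZ chain is the unitary dynamics of spins $1/2$ on $\Z$ with Hamiltonian
\begin{equation}\label{H}
H=\sum_x h_x,\qquad
h_x=\sigma^+_x\sigma^-_{x+1}+\sigma^-_x\sigma^+_{x+1}+\tfrac{\Delta}{2}\sigma_x\sigma_{x+1},
\end{equation}
where $\sigma_x$ stands for the Pauli matrix $\sigma^z_x$. The magnetization is
conserved. Its spreading in the infinite-temperature state $\av{\cdot}$ is measured by
\begin{equation}\label{MSD}
\Sigma^2(t)=\sum_{x\in\Z}x^2\av{\sigma_x(t)\sigma_0}.
\end{equation}
Transport is called ballistic if $\Sigma^2(t)$ grows like $t^2$, and diffusive if it
grows like $t$. We prove that it is diffusive for every $|\Delta|>1$.

Our starting point is an idea from stochastic dynamics. The generator of the
asymmetric simple exclusion process (ASEP) is similar, up to sign and boundary
terms, to \eqref{H} with $\Delta=(q+q^{-1})/2$. Belitsky and Sch\"utz \cite{BS}
convert the quantum algebra symmetry of this Hamiltonian, and of its multi-species
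version, into duality functions. These are exponentials $q^{\mathrm{height}}$ of the
integrated occupation number. They satisfy exact lattice continuity equations, and
they show that shocks move like particles which form bound states.

We carry this idea over to unitary dynamics. The bare exponential is unbounded, so we
record the height on a ladder with $K+1$ rungs, which is a representation of the same
quantum algebra. We then use both signs of the exponent at once. There are three results.

(i) {\it Exponential conservation laws:} The two exponentials give two conserved
densities with the same positive mean. Their difference is the magnetization. One
lives at the top of the ladder and the other at the bottom, so their product is
exponentially small in $K$ (Theorem \ref{T1}).

(ii) {\it Absence of ballistic transport:} The spin Drude weight vanishes. Moreover,
the normalized currents of two large ladders nearly agree after time averaging
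(Theorem \ref{T2}).

(iii) {\it Spin diffusion:} The limit $D=\lim_{t\to\infty}\Sigma^2(t)/(2t)$ exists and
$0<D<\infty$ (Theorem \ref{T3}). This is the main result.

\subsection{Setting of the problem}

Deriving diffusion from a translation-invariant Hamiltonian dynamics is a basic problem
of statistical mechanics, and the XXZ chain is its most studied quantum instance; see
the review \cite{RMP}. Energy transport in this chain is ballistic \cite{ZNP}. So is
spin transport at a dense set of anisotropies in $|\Delta|<1$ \cite{P11}.

For $|\Delta|>1$ and zero magnetization, the thermodynamic Bethe ansatz predicts a
vanishing spin Drude weight \cite{Zo,IDN}, and simulations show diffusion \cite{Zn}.
Generalized hydrodynamics gives a finite value of $D$ \cite{DBD,GV}. These arguments
assume, among other things, that the known conserved quantities are complete.

The rigorous results that we know of are lower bounds. They come from observables that are
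quadratic in conserved densities, a method introduced by Prosen \cite{P14} and developed
in \cite{MKP,D1}. An upper bound is harder, since it must exclude the effect of every
conserved quantity, known or not. To our knowledge even $\Sigma^2(t)=o(t^2)$ had not been
proved. Our argument needs no completeness assumption and no Bethe ansatz.

Several ingredients besides \cite{BS} have predecessors. The ladder operator is the Lax
operator of \cite{KR}, and its basic identity is Sutherland's relation \cite{Su}.
Conserved quantities built from higher-dimensional auxiliary spaces were studied in
\cite{IMP}. In the limit $q\to\infty$ the ladder resembles the carrier of a box-ball
system \cite{TM}. Our contact operator is a lattice $T\bar T$ operator, whose relation to
bilocal charges is explained in \cite{PJT}. We use Gordin's martingale decomposition
\cite{Go}, and a version of Doyon's hydrodynamic projection \cite{D2} which we prove in
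the form needed. The physical picture of large, almost immobile bound states displaced by
passing magnons is due to \cite{GV}; see also \cite{MY}. The new ingredient is the mutual
exclusion of the two exponentials, used at all scales $K$ to obtain an upper bound.

\subsection{Structure of the paper}

Section 2 introduces extensive observables and the ladder. Section 3 contains the three
theorems, and Section 4 proves them. The Appendix verifies the Sutherland relation and
records a moment bound.

\section{The easy-axis XXZ chain}

\subsection{Definitions and notation}

Conjugation by $\prod_{x\ \mathrm{even}}\sigma_x$ maps $H$ with anisotropy $\Delta$ to $-H$
with anisotropy $-\Delta$, and \eqref{MSD} is even in $t$. We may therefore assume
\[
\Delta=\cosh\eta,\qquad \eta>0,\qquad q=e^{\eta},\qquad\kappa=\sinh\eta .
\]
The letters $C,c$ denote positive constants that depend only on $\eta$, unless stated otherwise.

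The state $\av{\cdot}$ is the normalized trace. We work in the von Neumann algebra that
the spins generate in this state, and in its space $L^2$ with $(A,B)=\av{A^\dagger B}$.
We write $\|\cdot\|$ for the $L^2$ norm, $\|\cdot\|_p$ for the $L^p$ norm and
$\|\cdot\|_\infty$ for the operator norm. For scalar sequences, $\|\cdot\|_p$ is the
$\ell^p$ norm and $\nabla$ is the discrete gradient. We put $A\circ B=(AB+BA)/2$.

An operator is \emph{local} if it acts on finitely many sites. Products of Pauli matrices,
called \emph{strings}, form an orthonormal basis of $L^2$. The \emph{range} of a string is the
diameter of its support. The shift by one site to the right is $T$, and $E_x$ is the
normalized partial trace over all sites to the right of $x$.

The dynamics is $A(t)=e^{t\delta}A$ with $\delta A=i[H,A]$. It preserves all $L^p$ norms.
We use two standard facts \cite{BR,LR}. Local operators are analytic vectors, and hence a
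core, for the skew-adjoint operator $\delta$ on $L^2$. By the Lieb--Robinson bound, the
support of an operator grows by at most $C|t|$ in time $t$, up to exponentially decaying tails.

The magnetization satisfies
\[
\delta\sigma_x=j_{x-1}-j_x,\qquad
j_x=i[h_x,\sigma_{x+1}]=2i(\sigma^+_x\sigma^-_{x+1}-\sigma^-_x\sigma^+_{x+1}).
\]

\subsection{Generator for extensive observables}

\begin{df}
Let $\cH=(E_0-E_{-1})L^2$ be the closed span of the strings whose rightmost site is $0$.
Each $A\in L^2$ has an orthogonal expansion $A=\av A+\sum_xT^xA^{(x)}$ with $A^{(x)}\in\cH$.
We call $A$ \emph{summable} if $\sum_x\|A^{(x)}\|<\infty$, and then put
$\ext A=\sum_xA^{(x)}\in\cH$.
\end{df}

The vector $\ext A$ represents the sum of all translates of $A$. In particular
$\ext{TA}=\ext A$. We write $\sigma=\ext{\sigma_0}$ and $J=\ext{j_0}$. For $Y\in\cH$ and a
sequence $\chi$ we put $Y(\chi)=\sum_x\chi_xT^xY$, so that $\|Y(\chi)\|=\|Y\|\|\chi\|_2$.

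\begin{lmm}\label{Lgen}
(a) On the traceless part $\ell^2(\Z)\otimes\cH$ of $L^2$ one has
\begin{equation}\label{split}
\delta=\cL+(T-1)\cB-(T^{-1}-1)\cB^\dagger ,
\end{equation}
where $\cB$ is bounded on $\cH$ and $\cL$ is skew-adjoint on $\cH$, with the local elements as
a core. If $A$ and $\delta A$ are summable, then $\cL\ext A=\ext{\delta A}$.

(b) If $\zeta$ multiplies each string by a bounded function of its range with Lipschitz constant
$1/w$, then $\cL\zeta-\zeta\cL$ has norm at most $C/w$.
\end{lmm}

\begin{proof}
Commutation with $H$ moves the right end of a string by at most one site. The part that moves
it to the right is $T\cB A=i[h_0,A]$, which is bounded. By skew-adjointness the part that moves
it to the left is $-T^{-1}\cB^\dagger$. This gives \eqref{split}. Since $\delta-\cL$ is bounded,
$\cL$ inherits the core, and summing \eqref{split} over the components gives the last claim of (a).

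Similarly, $\cL$ changes the range by at most one. The part that raises it is the sum of $\cB$ and
its mirror image, and the part that lowers it is minus the adjoint. Both are bounded, which gives (b).
\end{proof}

Put $\cV=-\cB-\cB^\dagger$. Let $\Pi$ be the orthogonal projection onto $\ker\cL$, and let
$V=\Pi\cV\Pi$. The operators $\cV$ and $V$ are bounded and self-adjoint. By \eqref{split}, every
$a\in\ker\cL$ satisfies a continuity equation: with $a_x=T^xa$,
\begin{equation}\label{cur}
\delta a_x=b_{x-1}-b_x,\qquad b_x=-T^x(T\cB a+\cB^\dagger a),\qquad\ext{b_0}=\cV a .
\end{equation}
The traceless current $b$ is unique. In particular $\cV\sigma=J$.

For $Y\in\cH$ and $t,\ell>0$ we define two seminorms,
\[
N_t(Y)=\frac1{\sqrt t}\Big\|\int_0^te^{s\cL}Y\,ds\Big\|,\qquad
|Y|_\ell=\inf_\Psi\Big(\|Y-\cL\Psi\|+\frac{\|\Psi\|}{\ell}\Big).
\]
As $\ell\to\infty$, $|Y|_\ell$ decreases to $\|\Pi Y\|$. For every $s>0$,
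\begin{equation}\label{norms}
N_t(\cL\Psi+\rho)\le\frac{2\|\Psi\|}{\sqrt t}+\sqrt t\,\|\rho\|,\qquad
|Y|_\ell\le\Big\|\frac1s\int_0^se^{u\cL}Y\,du\Big\|+\frac{s\|Y\|}{\ell}.
\end{equation}
The second bound follows by taking $\Psi=-\int_0^s(1-u/s)e^{u\cL}Y\,du$.

The continuity equation and two summations by parts show that the second derivative of
$\Sigma^2(t)$ is $2(J,e^{t\cL}J)$. Hence
\begin{equation}\label{GK}
\Sigma^2(t)=2\int_0^t(t-s)(J,e^{s\cL}J)\,ds=t\,N_t(J)^2 .
\end{equation}

\begin{df}
Let $(A,k^A)$ and $(B,k^B)$ be densities and currents, so that $\delta A_x=k^A_{x-1}-k^A_x$ and
likewise for $B$. Their \emph{contact operator} is
\[
\cO_x(A,B)=A_x\circ k^B_x-k^A_x\circ B_{x+1}.
\]
For $a\in\ker\cL$ we put $\cO(a)=\ext{\cO_0(a,\sigma)}$, with the current \eqref{cur}.
\end{df}

The map $a\mapsto\cO(a)$ is linear and bounded. Also $\cO(\sigma)=0$, because $j_x$ anticommutes
with $\sigma_x$ and $\sigma_{x+1}$.

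\subsection{The quantum algebra and the ladder}

Fix an integer $K\ge8$. A bound of the form $K^C$ then absorbs constant factors. The \emph{ladder}
is $\mathbb C^{K+1}$, with basis $|m\rangle$, $m=-K/2,\dots,K/2$, and level operator
$S|m\rangle=m|m\rangle$. On the ladder and one spin define
\[
n=\sinh\tfrac{\eta(K+1)}2,\qquad\mu=\eta\big(S+\tfrac12\sigma\big),\qquad
c_m=\sqrt{n^2-\sinh^2\eta(m+\tfrac12)} .
\]
Let $X$ exchange $|m,\uparrow\rangle$ and $|m+1,\downarrow\rangle$ with amplitude $c_m$, and let it
annihilate $|K/2,\uparrow\rangle$ and $|{-K/2},\downarrow\rangle$. Thus
$X=\kappa(S^+\sigma^-+S^-\sigma^+)$, where $S^\pm$ generate the $(K+1)$-dimensional representation
of $U_q[\mathfrak{sl}(2)]$. The operator $X$ commutes with $\mu$, anticommutes with $\sigma$, and
satisfies $X^2=n^2-\sinh^2\mu$. Consequently
\[
R=\frac{\sigma\sinh\mu+X}{n}
\]
is self-adjoint and unitary. We also put
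\begin{equation}\label{g}
v^\pm=\frac{e^{\pm\mu}}{2n},\qquad G=v^++v^-,\qquad g^\pm=Rv^\pm,\qquad g^0=RG .
\end{equation}
These operators commute with each other and have norm at most $C$.

A subscript indicates the site on which such an operator acts. The Lax operator
$\sL(u)=\sinh(u+\sigma\mu)+X$ satisfies the Sutherland relation
\begin{equation}\label{Suth}
[h_1,\sL_2\sL_1]=\kappa(\sL_2\sL_1'-\sL_2'\sL_1),
\end{equation}
where the prime denotes $d/du$; see the Appendix. Note that $\sL(0)=nR$ and $\sL'(0)=nG$.

\begin{df}
Fix a large $L$, and put $U_x=R_xR_{x-1}\cdots R_{-L}$. Let $O$ act on the ladder and the sites
$1,\dots,p$, and commute with $S+\frac12\sum_{y=1}^p\sigma_y$. The operators
\[
\hat O_x=U_{x-1}^\dagger\,(T^{x-1}O)\,U_{x-1}
\]
are called \emph{ladder observables}. They evolve under
$\tilde\delta=i[\tilde H,\cdot\,]$ with $\tilde H=\kappa g^0_{-L}+\sum_{x\ge-L}h_x$.
Their \emph{projections} onto the chain are
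\[
O^\flat_x=\lim_{L\to\infty}\mathrm{tr}_{\rm ladder}\,\hat O_x ,
\]
where the trace is normalized.
\end{df}

Sums and products of ladder observables are ladder observables, and $\hat\sigma_x=\sigma_x$,
$\hat\jmath_x=j_x$. Only the case of bounded $p$ will occur. Tracing out both the ladder and the site
$-L$ removes the conjugation by $R_{-L}$. The limit defining $O^\flat_x$ is therefore that of a bounded
martingale, and it exists in $L^2$.

The map $\flat$ is unital and completely positive. It preserves the trace, and it commutes with $E_x$,
with shifts, and with multiplication by local operators of the chain.

\subsection{Remarks on the hydrodynamic picture}

The following description is only a guide. Away from its ends the ladder follows the height
$\sum_{y\le x}\sigma_y$. The density $g^+$ counts the steps blocked at the top, and $g^-$ those blocked
at the bottom. The sequence of blocked steps is a coarse-grained pattern of the magnetization. The
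dynamics can displace this pattern, but it can hardly reorder it, because $g^+$ and $g^-$ never meet.
The spin current is then the magnetization times the velocity of the pattern. Both factors have mean
zero, so the current is quadratic in fluctuations, and this produces diffusion.

\section{Results}

\subsection{Exponential conservation laws}

On the ladder and the sites $1,2$ define the self-adjoint operators
\begin{equation}\label{k}
k^\pm=\pm\frac{i\kappa}{n}X_1\sigma_1v_1^\pm-i[h_1,g^\pm_1].
\end{equation}
We add the subscript $K$ when more than one ladder is involved.

\begin{theo}\label{T1} (Exponential conservation laws)

\noindent(i) One has $\tilde\delta\hat g^\pm_x=\hat k^\pm_{x-1}-\hat k^\pm_x$. The normalized trace of
$g^\pm$ over the spin is $\kappa q^{\pm2S}/(4n^2)$, and
\[
\av{g^\pm}=\theta_K:=\frac{\coth(\eta(K+1)/2)}{2(K+1)} .
\]

\noindent(ii) There are functions $F^\pm(S)$, bounded by $K^C$, such that the densities and currents
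\[
\hat a^\pm_x=\hat g^\pm_x-\theta_K+\hat F^\pm_{x+1}-\hat F^\pm_x,\qquad
\hat b^\pm_x=\hat k^\pm_x-\tilde\delta\hat F^\pm_{x+1}
\]
are bounded by $K^C$ and satisfy
\[
E_{x-1}\hat a^\pm_x=E_{x-1}\hat b^\pm_x=0,\qquad
\hat a^+_x-\hat a^-_x=\sigma_x,\qquad\hat b^+_x-\hat b^-_x=j_x .
\]
The projection $a^{\pm\flat}_0$ lies in $\ker\cL$, and its current is $b^{\pm\flat}$.

\noindent(iii) For one ladder, $\|\cO_x(\hat g^+,\hat g^-)\|_\infty\le Cq^{-K}$. For two ladders of sizes
$K$ and $K'\in\{K,2K\}$,
\[
\|\cO_x(g_K^{+\flat},g_{K'}^{-\flat})\|\le Ce^{-cK}.
\]
\end{theo}

The normalized density
\[
u_K=a^{+\flat}_{K,0}/\theta_K\in\ker\cL
\]
has norm at most $K^C$. Its current $\cV u_K$ is the velocity of the pattern in Section 2.4.

\subsection{Absence of ballistic transport}

\begin{theo}\label{T2} (Slow currents)
For every $p>0$ there are constants $C_p$ and $p'\ge p$, depending only on $p$ and $\eta$, such that
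\[
|J|_\ell+|\cV(u_{2K}-u_K)|_\ell\le C_pK^{-p}\qquad\text{for all }K\ge8,\ \ell\ge K^{p'}.
\]
In particular the spin Drude weight $\|\Pi J\|^2$ is zero.
\end{theo}

\subsection{Spin diffusion}

\begin{theo}\label{T3} (Diffusion)
For every $|\Delta|>1$ the limit
\[
D=\lim_{t\to\infty}\frac1{2t}\sum_{x\in\Z}x^2\av{\sigma_x(t)\sigma_0}
\]
exists, and $0<D<\infty$. For $\Delta>1$ it is given by
\begin{equation}\label{Dformula}
D=\frac12\lim_{K\to\infty}(u_K,|V|u_K),
\end{equation}
where $K$ runs through the powers of two.
\end{theo}

\begin{rem}
1) By \eqref{GK}, the Green--Kubo integral of the current autocorrelation converges to $D$ in the
Ces\`aro sense.

\noindent 2) The operator $V$ is the velocity operator of linearized Euler hydrodynamics on the space of
all conserved quantities. Formula \eqref{Dformula} has the form of the kinetic prediction of \cite{GV}.
We do not evaluate it.

\noindent 3) The theorem concerns infinite temperature and the second moment. We make no claim about
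finite temperature or about a Gaussian shape of the correlation function. The constants are not uniform
as $\Delta\downarrow1$.
\end{rem}

\section{Proofs}

\subsection{Proof of Theorem \ref{T1}}

\subsubsection{Continuity equations}

For an operator $O_2$ on the ladder and site $2$ write $\tilde O_2=R_1O_2R_1$, and let $W=R_2R_1$.
At $u=0$, relation \eqref{Suth} gives
\begin{equation}\label{S0}
W^\dagger[h_1,W]=\kappa(g_1^0-\tilde g^0_2),\quad\text{that is,}\quad
R_1(h_1+\kappa g^0_1)R_1=R_2h_1R_2+\kappa g^0_2 .
\end{equation}
By induction on $x$,
\[
U_x\tilde HU_x^\dagger=\sum_{y<x}h_y+R_{x+1}h_xR_{x+1}+\kappa g^0_{x+1}+\sum_{y>x}h_y .
\]
Let $O$ act on the ladder and on sites larger than $x+1$. Then $R_{x+1}OR_{x+1}$ commutes with the first
two terms on the right, and so
\begin{equation}\label{rule}
\tilde\delta\big(U_{x+1}^\dagger OU_{x+1}\big)
=U_x^\dagger\, i\Big[\kappa g^0_{x+1}+\sum_{y>x}h_y,\;R_{x+1}OR_{x+1}\Big]U_x .
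\end{equation}
Thus $\tilde\delta$ maps ladder observables to ladder observables, in a way that does not depend on $L$.
On local operators away from $-L$ it agrees with $\delta$. Testing against these operators shows that
$\flat$ intertwines $\tilde\delta$ and $\delta$.

Multiply \eqref{Suth} on both sides by $e^{\pm u(\sigma_1+\sigma_2)/2}$, which commutes with $h_1$. At $u=0$
the derivative of $e^{\pm u\sigma/2}\sL e^{\pm u\sigma/2}$ is $e^{\pm\mu}$, and that of
$e^{\pm u\sigma/2}\sL'e^{\pm u\sigma/2}$ is $\pm\sigma e^{\pm\mu}$. Writing $v=v^\pm$ and $g=g^\pm$, we obtain
\[
[h_1,v_2R_1+R_2v_1]=\kappa\big(v_2G_1-G_2v_1\pm R_2\sigma_1v_1\mp\sigma_2v_2R_1\big).
\]
Now $v_2R_1+R_2v_1=W(g_1+\tilde g_2)$, $W^\dagger v_2G_1=\tilde g_2g^0_1$ and
$W^\dagger G_2v_1=\tilde g^0_2g_1$. Multiplying by $W^\dagger$ and using \eqref{S0} gives
\begin{equation}\label{S1}
[h_1,g_1]+[h_1+\kappa g^0_1,\tilde g_2]=\kappa(\gamma_1-\tilde\gamma_2),
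\end{equation}
where
\[
\gamma=\pm R\sigma v-Gv=\pm\frac{X\sigma v}{n}-\frac1{2n^2}.
\]
By \eqref{rule}, $\tilde\delta\hat g_2$ is $i[\kappa g^0_1+h_1+h_2,\tilde g_2]$ conjugated by $U_0$. By
\eqref{S1} and \eqref{k} this equals $\hat k_1-\hat k_2$.

Since $X$ is off-diagonal in the spin, the normalized trace of $g^\pm$ over the spin is the average of
$\sigma\sinh\mu\,e^{\pm\mu}/(2n^2)$ over $\sigma=\pm1$. This is $\kappa q^{\pm2S}/(4n^2)$. Averaging over $S$
gives $\theta_K$, and (i) is proved.

\subsubsection{Martingale form}

Suppose that the ladder is at level $m$ and the spin has a definite value $\sigma$. Apply $R$ and trace out
the spin. The level then remains $m$ with probability
\begin{equation}\label{block}
\beta(m+\sigma/2),\qquad\beta(\nu)=\frac{\sinh^2\eta\nu}{n^2},
\end{equation}
and otherwise it becomes $m+\sigma$. No off-diagonal terms arise.

For a uniformly random spin this defines a symmetric birth-and-death kernel $P$. Its nearest-neighbour
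transition probabilities are at least $(1-q^{-2})/2$, and it is aperiodic because $\beta=1$ at the ends.
If $f$ has mean zero, the equation $(1-P)F=f$ can be solved by two summations, with
$\|F\|_\infty\le CK^2\|f\|_\infty$. For every function $F(S)$ we have
$E_{x-1}\hat F_{x+1}=\widehat{(PF)}_x$.

\begin{lmm}\label{Lsum}
Every ladder observable has a summable projection, and $\|\ext{O^\flat_0}\|\le K^C\|O\|_\infty$.
\end{lmm}

\begin{proof}
The partial trace of $O$ over the spins commutes with $S$, so it is a function $f(S)$. Then
$E_{-r-1}\hat O_0=\widehat{(P^rf)}_{-r}$ converges exponentially fast to $\av O$, which gives summability.
Solve $(1-P)F=f-\av O$. The operator $M=\hat O_0-\av O+\hat F_1-\hat F_0$ satisfies $E_{-1}M=0$. Hence
$M^\flat$ has boundedly many components, and $\ext{O^\flat_0}=\ext{M^\flat}$.
\end{proof}

Let $F^+$ solve $(1-P)F^+=\kappa q^{2S}/(4n^2)-\theta_K$, and put $F^-=F^+-S$. Then $E_{x-1}\hat a^+_x=0$.

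Put $w=g^+-g^-=R\sinh\mu/n$. Since $\sigma\circ R=\sinh\mu/n$, we have $R\sigma R=2w-\sigma$. As $R$ commutes
with $S+\sigma/2$, it follows that
\[
RSR=S+\sigma-w .
\]
This gives $\hat a^+_x-\hat a^-_x=\sigma_x$, and hence also $E_{x-1}\hat a^-_x=0$.

For any $F(S)$, rule \eqref{rule} represents $\tilde\delta\hat F_2$ by
\begin{equation}\label{dF}
i[\kappa g^0_1+h_1,R_1FR_1]=\frac{i\kappa}{n}G_1[F,X_1]+i[h_1,R_1FR_1].
\end{equation}
The partial trace over the spins vanishes for \eqref{dF} and for \eqref{k}. Indeed, in each case the first
term is off-diagonal in $\sigma_1$, and the second is a commutator with an operator on the spins. Thus
$E_{x-1}\hat b^\pm_x=0$.

For $F=S$ we have $[S,X]=X\sigma$, and \eqref{dF} becomes
\[
\frac{i\kappa}{n}G_1X_1\sigma_1-j_1-i[h_1,w_1]=k^+-k^--j_1 .
\]
This gives $\hat b^+_x-\hat b^-_x=j_x$. Applying $\flat$ and Lemma \ref{Lgen} completes the proof of (ii).

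\subsubsection{Mutual exclusion}

The operator $\cO_1(\hat g^+,\hat g^-)$ is a sum of two products $\pm A\circ B$, conjugated by $U_0$. Here
$A\in\{g^+_1,k^+\}$ and $B\in\{k^-,\tilde g^-_2\}$ are self-adjoint. Each contains the factor $v^+$ or $v^-$
respectively, and all its other factors are bounded and change $S$ by at most one. Therefore
\begin{equation}\label{loc}
\|Aq^{-S}\|_\infty\le C/n,\qquad\|Bq^{S}\|_\infty\le C/n .
\end{equation}
So $\|AB\|_\infty\le C/n^2\le Cq^{-K}$, which is the first claim of (iii).

For two ladders we take $x=0$ and separate $A^\flat$ from $B^\flat$ by a classical event. Let
$d=\lfloor K/8\rfloor$, and let $r^*$ be the first $r$ with $|\sigma_{-1}+\dots+\sigma_{-r}|=d$. Let
$\mathcal G_\pm$ be the event that $r^*\le K^3$ and that this sum equals $\pm d$. The probability of
$r^*>K^3$ is at most $e^{-cK}$. Let $Z$ be the indicator of $\mathcal G_+$, viewed as a diagonal operator. Then
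\[
\|A^\flat B^\flat\|\le C\big(\|A^\flat(1-Z)\|+\|ZB^\flat\|\big).
\]

Let $m_x$ be the level after site $x$ in the classical chain \eqref{block}, driven by independent uniform
spins. By \eqref{loc} we have $A^2\le Cn^{-2}q^{2S}$. The Kadison--Schwarz inequality
$(A^\flat)^2\le(A^2)^\flat$ then gives
\[
\|A^\flat(1-Z)\|^2\le C\,\mathbf E\big[q^{-2(K/2-m_{-1})};\ \mathcal G_+^c\big].
\]
It remains to bound the probability of $\mathcal G_-\cap\{m_{-1}\ge K/2-d/2\}$.

Let $w_x=\sigma_x-(m_x-m_{x-1})\in\{0,\pm1\}$ record the blocked steps. We claim that on this event there is
$y\in[-K^3-1,-1]$ with
\begin{equation}\label{bad}
m_x\ge\tfrac12\ \text{ for }y\le x\le-1,\qquad\sum_{y<x\le-1}w_x\le-\frac d2 .
\end{equation}
If the level is at least $1/2$ throughout $[-r^*-1,-1]$, take $y=-r^*-1$. The spins then sum to $-d$, while the
level falls by at most $d/2$. Otherwise let $y-1$ be the last site of that interval with level below $1/2$.
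After $y$ the spins sum to at most $d$, while the level rises by at least $K/2-d/2-1\ge3d/2$. This proves the claim.

For $m\ge1/2$ we have $\beta(m-\frac12)\le q^{-2}\beta(m+\frac12)$. Hence $q^{-2\sum w_x}$, killed when the level
drops below $1/2$, is a supermartingale. For fixed $y$ the probability of \eqref{bad} is thus at most $q^{-d}$.
A union bound gives $\|A^\flat(1-Z)\|\le Ce^{-cK}$.

The same argument with all signs reversed, applied to the ladder of size $K'$, gives
$\|ZB^\flat\|\le Ce^{-cK}$. This proves (iii).\qed

\subsection{Proof of Theorem \ref{T2}}

\subsubsection{Contact identities}

Write $\cO_x\equiv\cO'_x$ if the difference has the form $\delta\Lambda_x+\Gamma_x-\Gamma_{x-1}$, where
$\Lambda_x$ and $\Gamma_x$ are translates of operators bounded by $K^C$. We use this notation for ladder
observables, with $\tilde\delta$ in place of $\delta$, and also for products of projected observables. The
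Leibniz rule holds for the latter because they and their derivatives are bounded.

Consider the substitution of $(A_x+Z_x-Z_{x-1},\,k_x-\delta Z_x)$ for a pair $(A_x,k_x)$. By the Leibniz rule,
making it in the first or in the second argument changes $\cO_x(A,B)$ by
\begin{gather*}
\delta(Z_x\circ B_{x+1})+Z_x\circ k^B_{x+1}-Z_{x-1}\circ k^B_x,\\
-\delta(A_x\circ Z_x)+k^A_{x-1}\circ Z_x-k^A_x\circ Z_{x+1},
\end{gather*}
respectively. Both are $\equiv0$. Subtracting the means then gives, for $K'\in\{K,2K\}$,
\begin{equation}\label{pin}
\cO_x(a^+_K,a^-_{K'})\equiv\cO_x(g^+_K,g^-_{K'})+\theta_{K'}b^+_{K,x}-\theta_Kb^-_{K',x}.
\end{equation}
This holds for the projected observables. For $K'=K$ it also holds for the observables of a single ladder.

\begin{prop}\label{Pone}
One has $J+\cO(u_K)=\cL\Psi+\rho$ with $\|\Psi\|\le K^C$ and $\|\rho\|\le K^Cq^{-K}$.
\end{prop}

\begin{proof}
Work with a single ladder. For any density,
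\[
\cO_x(A,A)=-\tfrac12\delta(A_x^2)+k_{x-1}\circ A_x-k_x\circ A_{x+1}\equiv0 .
\]
Since $\sigma=\hat a^+-\hat a^-$ and $j=\hat b^+-\hat b^-$, identity \eqref{pin} gives
\[
\cO_x(\hat a^+,\sigma)\equiv-\cO_x(\hat a^+,\hat a^-)\equiv-\cO_x(\hat g^+,\hat g^-)-\theta_Kj_x .
\]
Apply $\flat$ and $\ext{\cdot}$, and divide by $\theta_K$. The bounds follow from Lemma \ref{Lsum} and
Theorem \ref{T1}(iii).
\end{proof}

\subsubsection{Comparison of two ladders}

Let $A=a_K^{+\flat}$ and $B=a_{K'}^{-\flat}$, with currents $b^A$ and $b^B$. Put
\[
Y=\ext{\theta_{K'}b^A_0-\theta_Kb^B_0}=\theta_K\theta_{K'}\cV(u_K-u_{K'})+\theta_KJ .
\]
For an integer $M\ge2$ let $\chi_x=(1-|x|/M)_+$ and $\tilde\chi_x=\chi_x\chi_{x+1}$. Consider the bilocal operator
\[
\Phi=\sum_{x<y}\chi_x\chi_y\,A_x\circ B_y .
\]
Summation by parts gives
\begin{align*}
\delta\Phi=\sum_x\tilde\chi_x\cO_x(A,B)
&+\sum_{x\le y-2}(\chi_{x+1}-\chi_x)\chi_y\,b^A_x\circ B_y\\
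&+\sum_{x<y}\chi_x(\chi_{y+1}-\chi_y)\,A_x\circ b^B_y .
\end{align*}

Each of $A_x,B_x,b^A_x,b^B_x$ is bounded by $K^C$, is annihilated by $E_{x-1}$, and acts on sites up to $x+1$.
In each double sum, terms with different $y$ of the same parity are therefore orthogonal. The same holds for the
inner sum over $x$. It follows that $\|\Phi\|\le K^CM$, and that the last two sums have norm at most $K^C$.

Insert \eqref{pin} into the first sum, and use Theorem \ref{T1}(iii), the triangle inequality and
$\|\nabla\tilde\chi\|_1\le2$. The result is
\[
Y(\tilde\chi)=\delta\Theta+\rho,\qquad\|\Theta\|\le K^CM,\qquad\|\rho\|\le K^C(1+Me^{-cK}).
\]

By \eqref{split} and Duhamel's formula,
\[
\|e^{u\delta}Y(\tilde\chi)-(e^{u\cL}Y)(\tilde\chi)\|\le Cu\|Y\|\|\nabla\tilde\chi\|_2 .
\]
Here $\|\tilde\chi\|_2\ge c\sqrt M$ and $\|\nabla\tilde\chi\|_2\le C/\sqrt M$. Averaging over $u\in[0,s]$ gives
\[
\Big\|\frac1s\int_0^se^{u\cL}Y\,du\Big\|
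\le K^C\Big(\frac{\sqrt M}{s}+\frac1{\sqrt M}+\sqrt Me^{-cK}+\frac sM\Big).
\]
Take $M=K^{4r}$ and $s=K^{3r}$ with an integer $r$. By \eqref{norms},
\[
|Y|_\ell\le C_rK^{C-r}+K^{C+3r}/\ell ,
\]
where the exponent $C$ does not depend on $r$. Recall that $\theta_K\ge1/(2K+2)$. The case $K'=K$ now gives the
bound on $J$, and the case $K'=2K$ then gives the bound on $\cV(u_{2K}-u_K)$. Letting $K\to\infty$ shows that
$\Pi J=0$.\qed

\subsection{Proof of Theorem \ref{T3}}

\subsubsection{Preliminary remarks}

Proposition \ref{Pone} replaces $J$ by $-\cO(u_K)$, provided that $K$ is of order $\log t$. Using it directly would
lose powers of $\log t$. We therefore proceed in four steps:
(a) we bound $N_t(\cO(a))$ for an arbitrary conserved density $a$;
(b) we use Theorem \ref{T2} to lower $K$ to a fixed value;
(c) we compute the limit of $N_t(\cO(a))$ for fixed $a$;
(d) we show that $D>0$.

\subsubsection{Auxiliary results}

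Fix a smooth function $\varphi$ on $[0,\infty)$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty)$. For $\ell\ge50$ and $r\ge1$ put $\psi_r=\varphi(r/\ell)-\varphi((r+1)/\ell)$, and let $\psi_r=0$ for
$r\le0$. Then $\|\psi\|_2\le C\ell^{-1/2}$ and $\|\nabla\psi\|_2\le C\ell^{-3/2}$.

For $A,B\in\cH$, with $B$ of range at most $\ell/3$, define
\[
A\otimes B=\ext{A\,B(\psi)} .
\]
In each string of this product, the rightmost gap longer than $\ell/3$ separates the two factors. Hence
\begin{equation}\label{tens1}
\|A\otimes B\|=\|A\|\|B\|\|\psi\|_2 .
\end{equation}
Suppose that $A$ is in the domain of $\cL$ and $B$ has range at most $\ell/4$. Apply the Leibniz rule and
\eqref{split} to both factors. The terms containing $T^{\pm1}-1$ replace $\psi$ by a discrete gradient, so
\begin{equation}\label{tens2}
\cL(A\otimes B)=\cL A\otimes B+A\otimes\cL B+O(\|A\|\|B\|\ell^{-3/2}).
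\end{equation}

\begin{prop}\label{Pa} (Item (a))
Let $a\in\ker\cL$ and $\Phi=\sum_{r\ge1}\varphi(r/\ell)\ext{a\sigma_r}$. Then $\|\Phi\|\le\sqrt{2\ell}\,\|a\|$ and
\begin{equation}\label{contact}
\cO(a)=\cL\Phi-\cV a\otimes\sigma+a\otimes J+O(\|a\|\ell^{-3/2}).
\end{equation}
For $Y\in\cH$ and $50\le\ell\le t$,
\begin{equation}\label{fast}
N_t(Y\otimes\sigma)\le C\sqrt{t/\ell}\;|Y|_\ell,\qquad
N_t(a\otimes J)\le C\sqrt{t/\ell}\;\|a\|\,|J|_\ell .
\end{equation}
Consequently
\begin{equation}\label{main}
N_t(\cO(a))\le C\|a\|\sqrt{\ell/t}
+C\sqrt{t/\ell}\,\Big(|\cV a|_\ell+\|a\|\,|J|_\ell+\frac{\|a\|}{\ell}\Big).
\end{equation}
\end{prop}

\begin{proof}
The vectors $\ext{a\sigma_r}$, $r\ge1$, are orthogonal and have norm $\|a\|$. This bounds $\Phi$. The two continuity
equations and a summation by parts give
\[
\cL\Phi=\cO(a)+\sum_{r\ge1}\psi_r\ext{b_0\sigma_{r+1}-a\,j_r}.
\]
Insert \eqref{cur} and $j_r=T^{r+1}J$. A shift of $\psi$ by one site costs $O(\|a\|\ell^{-3/2})$, and
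\eqref{contact} follows.

Write $Y=\cL\Psi+\rho$. By \eqref{tens2},
\[
Y\otimes\sigma=\cL(\Psi\otimes\sigma)+\rho\otimes\sigma+O(\|\Psi\|\ell^{-3/2}).
\]
Together with \eqref{norms} and \eqref{tens1} this gives the first bound in \eqref{fast}.

For the second bound write $J=\cL\Psi+\rho$. Let $\zeta$ be a cutoff in the range which equals $1$ up to $\ell/8$,
vanishes beyond $\ell/4$, and is linear in between. Since $\zeta J=J$, Lemma \ref{Lgen}(b) gives
\[
J=\cL\zeta\Psi+\rho',\qquad\|\rho'\|\le\|\rho\|+C\|\Psi\|/\ell .
\]
The range of $\rho'$ is at most $\ell/3$, so the previous argument applies to $a\otimes J$. Finally, \eqref{main}
follows from \eqref{norms}, \eqref{contact} and \eqref{fast}.
\end{proof}

\subsubsection{Main part of the proof}

\begin{prop}\label{Pb} (Item (b))
If $K_0\ge8$ is a power of two, then
\[
\limsup_{t\to\infty}N_t\big(J+\cO(u_{K_0})\big)\le C/K_0 .
\]
\end{prop}

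\begin{proof}
Let $K_t$ be a power of two between $\eta^{-1}\log t$ and $2\eta^{-1}\log t$. Proposition \ref{Pone} and
\eqref{norms} give
\[
N_t\big(J+\cO(u_{K_t})\big)\le K_t^C\,t^{-1/2}\to0 .
\]
For $K\le K_t$ apply \eqref{main} to $a=u_{2K}-u_K$ with $\ell=tK^{-p}$. For large $t$ we have $\ell\ge K^{p'}$ for all
these $K$. Theorem \ref{T2} then gives
\[
N_t\big(\cO(u_{2K}-u_K)\big)\le C_pK^{C-p/2},
\]
where the exponent $C$ does not depend on $p$. Fix $p$ so that the right-hand side is at most $C/K$, and sum over
$K=K_0,2K_0,\dots,K_t/2$.
\end{proof}

\begin{prop}\label{Pc} (Item (c))
For every $a\in\ker\cL$,
\[
\lim_{t\to\infty}N_t(\cO(a))^2=(a,|V|a).
\]
\end{prop}

\begin{proof}
We have $\cO(\sigma)=0$ and $V\sigma=\Pi J=0$. We may thus assume that $a$ lies in $\cH'$, the orthogonal complement
of $\sigma$. The operator $V$ preserves $\cH'$. Call a function $\R\to\cH$ \emph{simple} if it is a finite sum of
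smooth compactly supported functions times local elements. Throughout, $0\le u\le1$ and $t\to\infty$.

\medskip\noindent$\bullet$ {\it Step 1:} (One field)
For a smooth compactly supported $f:\R\to\cH$ put $f_t=t^{-1/2}\sum_xT^xf(x/t)$. Then $\|f_t\|$ tends to the norm of
$f$ in $L^2(\R;\cH)$. We claim that if $f$ takes values in $\ker\cL$, then
\begin{equation}\label{euler}
\|e^{ut\delta}f_t-f^u_t\|\to0,\qquad f^u=e^{uV\partial}f,
\end{equation}
where $\partial$ is the spatial derivative.

Since $V$ is bounded, $f^u$ is smooth and supported in a fixed compact set. By \eqref{split},
\[
t\,\delta f^u_t-\partial_uf^u_t=\big((1-\Pi)\cV\partial f^u\big)_t+O(1/t).
\]
The function in brackets takes values in the closure of the range of $\cL$. It is therefore uniformly within
$\varepsilon$ of $\cL\Psi^u$, where $\Psi^u$ is simple, smooth in $u$, and supported in a fixed compact set. Also
$(\cL\Psi^u)_t=\delta\Psi^u_t+O(1/t)$. In Duhamel's formula the term $\delta\Psi^u_t$ contributes $O(1/t)$ after an
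integration by parts in $u$. As $\varepsilon$ is arbitrary, \eqref{euler} follows.

\medskip\noindent$\bullet$ {\it Step 2:} (Two-field states)
For a simple function $f$ with values in $\cH'$ put
\[
\iota_tf=t^{-1/2}\sum_{r\in\Z}\ext{f(r/t)\circ\sigma_r}.
\]
For large $|r|$, the long gap in a string determines $r$ and both factors. The only ambiguous string is
$\sigma_0\sigma_r$, and it is excluded because $f\perp\sigma$. The bounded values of $r$ contribute $O(t^{-1/2})$.
Hence $\|\iota_tf\|\to\|f\|$.

For $f\in L^2(\R;\cH')$ and vectors $\xi_t\in\cH$, write $\xi_t\simeq f$ if
$\limsup_t\|\xi_t-\iota_tf'\|\to0$ as simple functions $f'$ tend to $f$. This relation is linear, and it preserves
inner products in the limit.

For a scalar $\chi\in C_c^\infty(\R)$ put $(g\star\chi)(r)=\int g(x)\chi(x+r)\,dx$ and $s_t=(\chi\sigma)_t$. A Riemann
sum shows that, for simple $g$ with values in $\cH'$,
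\begin{equation}\label{conv}
t^{-1/2}\ext{g_t\circ s_t}\simeq g\star\chi .
\end{equation}

\medskip\noindent$\bullet$ {\it Step 3:} (Evolution)
We claim that for $f$ with values in $\ker\cL\cap\cH'$,
\begin{equation}\label{evol}
\xi_t\simeq f\quad\Longrightarrow\quad e^{ut\cL}\xi_t\simeq e^{-uV\partial}f .
\end{equation}
Both evolutions are isometric. By linearity and density it suffices to treat $f=g^0\star\chi$, where $g^0$ is a smooth
compactly supported function times a vector of $\ker\cL\cap\cH'$.

Choose simple $\cH'$-valued functions $g$ and $\tilde g$ within distance $\varepsilon$ of $g^0$ and of
$e^{uV\partial}g^0$, supported in a fixed compact set. By \eqref{euler} and $V\sigma=0$,
\[
\limsup_t\|e^{ut\delta}g_t-\tilde g_t\|\le2\varepsilon,\qquad\|e^{ut\delta}s_t-s_t\|\to0 .
\]
By \eqref{wick}, the $L^8$ norms of all these fields are asymptotically bounded, uniformly in $\varepsilon\le1$. Use
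$\|\cdot\|_4\le\|\cdot\|^{1/3}\|\cdot\|_8^{2/3}$ and H\"older's inequality. They show that
\[
O_t=e^{ut\delta}(g_t\circ s_t)-\tilde g_t\circ s_t
\quad\text{satisfies}\quad\limsup_t\|O_t\|\le C'\varepsilon^{1/3},
\]
where $C'$ depends on $g^0$ and $\chi$ but not on $\varepsilon$.

By the Lieb--Robinson bound, $O_t$ is supported on $C't$ sites, up to exponentially small tails. The Cauchy--Schwarz
inequality then gives $\|\ext{O_t}\|\le\sqrt{C't}\,\|O_t\|+o(1)$. Finally,
$(e^{uV\partial}g^0)\star\chi=e^{-uV\partial}f$. Thus \eqref{conv} yields \eqref{evol} as $\varepsilon\to0$.

\medskip\noindent$\bullet$ {\it Step 4:} (The contact term)
Take $\ell=t$ in \eqref{contact}. Both $|J|_t$ and $|(1-\Pi)\cV a|_t$ tend to zero. By \eqref{fast},
\[
\frac1{\sqrt t}\int_0^te^{s\cL}\cO(a)\,ds
=(e^{t\cL}-1)\frac{\Phi}{\sqrt t}-\int_0^1e^{ut\cL}\sqrt t\,(Va\otimes\sigma)\,du+o(1).
\]
Extend $\varphi$ by zero to $r<0$, and let $\varphi'$ be its derivative on $r\ne0$. The strings $A\sigma_r$ with $r\ge1$
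have exact norms, so $a$ and $Va$ may be approximated by local elements. This gives $t^{-1/2}\Phi\simeq\varphi a$ and
$\sqrt t\,(Va\otimes\sigma)\simeq-\varphi'Va$.

By \eqref{evol} and dominated convergence of the inner products, $N_t(\cO(a))$ converges to the norm of
\[
(e^{-V\partial}-1)\varphi a+\int_0^1e^{-uV\partial}\varphi'Va\,du .
\]
At the spectral value $v$ of $V$ this is the function
\[
r\mapsto\varphi(r-v)-\varphi(r)+v\int_0^1\varphi'(r-uv)\,du .
\]
Only the unit jump of $\varphi$ at the origin contributes. The function therefore has modulus one between $0$ and $v$,
and it vanishes elsewhere. Its squared norm is $|v|$, and the spectral theorem completes the proof.
\end{proof}

By Propositions \ref{Pb} and \ref{Pc}, both $\limsup_tN_t(J)$ and $\liminf_tN_t(J)$ lie within $C/K$ of the finite
number $(u_K,|V|u_K)^{1/2}$, for every power of two $K\ge8$. Hence $N_t(J)$ converges to a finite limit. With
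\eqref{GK} this proves the existence of $D$ and formula \eqref{Dformula}.

It remains to prove positivity. We include the short argument, which follows the idea of \cite{P14}.

\begin{prop} (Item (d))
One has $D>0$.
\end{prop}

\begin{proof}
The total energy current is conserved \cite{ZNP}. That is, for $e=i[h_{-1},h_0]$ the derivative $\delta e$ is the
discrete gradient of a local operator. Put $Q=\sum_{r\in\Z}\varphi(|r|/t)\ext{e\circ\sigma_r}$. As in Step 2, and after a
summation by parts, $\|Q\|\le C\sqrt t$ and $\|\cL Q\|\le C/\sqrt t$.

The operator $e$ is the sum of $\frac\Delta2(j_{-1}\sigma_1+\sigma_{-1}j_0)$ and a term that exchanges the spins at $-1$
and $1$. The latter does not contribute to $(J,Q)$. So $(J,Q)=\Delta\|J\|^2=2\Delta$ for $t\ge1$.

Let $I_s=\int_0^se^{u\cL}J\,du$, so that $\|I_s\|=\Sigma(s)$. Then
\[
t\,(J,Q)=(I_t,Q)+\int_0^t(I_s,\cL Q)\,ds .
\]
Therefore $2\Delta t\le C\sqrt t\,\sup_{s\le t}\Sigma(s)$, which is incompatible with $D=0$.
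\end{proof}

This completes the proof of Theorem \ref{T3}.\qed

\appendix
\section{Some conventions and useful formulas}

{\it The Sutherland relation.} As a matrix in the spin, $\sL(u)$ has diagonal entries
$\mathsf A=\sinh(u+\frac\eta2+\eta S)$ and $\mathsf D=\sinh(u+\frac\eta2-\eta S)$. Its off-diagonal entries are
$\mathsf B=\kappa S^-$ and $\mathsf C=\kappa S^+$, where $\mathsf C|m\rangle=c_m|m+1\rangle$ and
$\mathsf B=\mathsf C^\dagger$. The addition theorem for $\sinh$ gives
\begin{align*}
\mathsf{BA}&=(\Delta\mathsf A+\kappa\mathsf A')\mathsf B,&
\mathsf{AB}&=\mathsf B(\Delta\mathsf A-\kappa\mathsf A'),\\
\mathsf{CA}&=(\Delta\mathsf A-\kappa\mathsf A')\mathsf C,&
\mathsf{AC}&=\mathsf C(\Delta\mathsf A+\kappa\mathsf A').
\end{align*}
The same four relations hold with $\mathsf D$ in place of $\mathsf A$ and $-\kappa$ in place of $\kappa$. Moreover,
\[
\mathsf{CB}-\mathsf{BC}=\kappa\sinh2\eta S=\kappa(\mathsf{AD}'-\mathsf A'\mathsf D).
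\]
The operator $h_1+\Delta/2$ acts as $\Delta$ on parallel spins and exchanges antiparallel spins. Hence these relations
are the entries of $[h_1,\sL_1\sL_2]=\kappa(\sL_1\sL_2'-\sL_1'\sL_2)$ that do not vanish identically. Exchanging the two
sites gives \eqref{Suth}.

\medskip\noindent
{\it Moments of smeared fields.} For a simple function $g$,
\begin{equation}\label{wick}
\limsup_{t\to\infty}\|g_t\|_8^8\le105\,\|g\|^8 .
\end{equation}
To see this, expand $\av{(g_t^\dagger g_t)^4}$. Traceless operators with disjoint supports commute and are uncorrelated.
In the limit, only the terms consisting of four separated pairs of overlapping factors survive. There are $105$
pairings, and each pair contributes at most $\|g\|^2$ in modulus.

\begin{thebibliography}{99}
\bibitem{BS} V. Belitsky and G.M. Sch\"utz, Self-duality and shock dynamics in the $n$-component priority ASEP,
arXiv preprint (2016).
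\bibitem{RMP} B. Bertini, F. Heidrich-Meisner, C. Karrasch, T. Prosen, R. Steinigeweg and M. \v Znidari\v c,
Rev. Mod. Phys. 93, 025003 (2021).
\bibitem{BR} O. Bratteli and D.W. Robinson, {\it Operator Algebras and Quantum Statistical Mechanics 2}, Springer (1997).
\bibitem{DBD} J. De Nardis, D. Bernard and B. Doyon, SciPost Phys. 6, 049 (2019).
\bibitem{D1} B. Doyon, J. Stat. Phys. 186, 25 (2022).
\bibitem{D2} B. Doyon, Commun. Math. Phys. 391, 293 (2022).
\bibitem{GV} S. Gopalakrishnan and R. Vasseur, Phys. Rev. Lett. 122, 127202 (2019).
\bibitem{Go} M.I. Gordin, Soviet Math. Dokl. 10, 1174 (1969).
\bibitem{IDN} E. Ilievski and J. De Nardis, Phys. Rev. Lett. 119, 020602 (2017).
\bibitem{IMP} E. Ilievski, M. Medenjak and T. Prosen, Phys. Rev. Lett. 115, 120601 (2015).
\bibitem{KR} P.P. Kulish and N.Yu. Reshetikhin, J. Soviet Math. 23, 2435 (1983).
\bibitem{LR} E.H. Lieb and D.W. Robinson, Commun. Math. Phys. 28, 251 (1972).
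\bibitem{MKP} M. Medenjak, C. Karrasch and T. Prosen, Phys. Rev. Lett. 119, 080602 (2017).
\bibitem{MY} M. Medenjak and T. Yoshimura, SciPost Phys. 9, 075 (2020).
\bibitem{PJT} B. Pozsgay, Y. Jiang and G. Tak\'acs, JHEP 03, 092 (2020).
\bibitem{P11} T. Prosen, Phys. Rev. Lett. 106, 217206 (2011).
\bibitem{P14} T. Prosen, Phys. Rev. E 89, 012142 (2014).
\bibitem{Su} B. Sutherland, J. Math. Phys. 11, 3183 (1970).
\bibitem{TM} D. Takahashi and J. Matsukidaira, J. Phys. A 30, L733 (1997).
\bibitem{Zn} M. \v Znidari\v c, Phys. Rev. Lett. 106, 220601 (2011).
\bibitem{Zo} X. Zotos, Phys. Rev. Lett. 82, 1764 (1999).
\bibitem{ZNP} X. Zotos, F. Naef and P. Prelov\v sek, Phys. Rev. B 55, 11029 (1997).
\end{thebibliography}

\end{document}
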